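\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cx}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\As}{\mathsf A}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Gb}{\mathbb G}
\newcommand{\nf}{\mathfrak n}
\newcommand{\mf}{\mathfrak m}
\newcommand{\qb}{\mathbf q}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\Dcoh}{D^b_{\mathrm{coh}}}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
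\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title[Coherent complexes and generators]{Complexes of coherent sheaves and generators on compact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact complex manifold. We show that the natural functor from the bounded derived category of coherent sheaves to the derived category of $\Oc_X$-modules with bounded coherent cohomology need not be an equivalence. This answers a question of Bondal and Van den Bergh, who proved that it is an equivalence for surfaces. There are counterexamples in every dimension at least three. We also show that the second category has a classical generator exactly when $X$ is Moishezon, which removes the homological smoothness hypothesis from a theorem of To\"en and Vaqui\'e. We work with Block's model of this category by flat superconnections.
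\end{abstract}
\maketitle

\section*{Introduction}

Write $\Dcoh(X)$ for the derived category of complexes of $\Oc_X$-modules with bounded coherent cohomology. When $X$ is a smooth projective variety, two facts about this category are in constant use:
\begin{itemize}
\item it is the bounded derived category of the abelian category $\Coh X$, so that every object is a complex of coherent sheaves, and
\item it is generated by a single object.
\end{itemize}
Both are proved with an ample line bundle. This paper is about what becomes of them on an arbitrary compact complex manifold. We will see that the first fails from dimension three on, and that the second holds precisely for Moishezon manifolds.

In the absence of an ample bundle one needs some other way to write objects down. Block \cite{Bl} found one, building on the twisted complexes of Toledo and Tong. Every object of $\Dcoh(X)$ is represented by a graded $C^\infty$ vector bundle of finite rank with a flat $\dbar$-superconnection, which he calls a cohesive module. Duals and cones of cohesive modules are given by linear algebra, and the support is the set where a finite complex of vector spaces fails to be exact.

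These features enter our two theorems in different measure. In the first, cohesive modules can represent the counterexample, which is the derived dual of the ideal of a point. The obstruction itself is an elementary piece of sheaf theory. Its geometric input is the local freeness of reflexive sheaves on a generic torus, which comes from the work of Voisin \cite{Vo} and Verbitsky \cite{Ve}. In the second theorem cohesive modules carry the whole proof. The objects built from a generator fall into countably many algebraic families of superconnections, each living on one fixed bundle. From the minors of these superconnections we manufacture meromorphic functions on $X$.

\section{Algebraic and analytic derived categories}

All complex manifolds are compact and connected unless we say otherwise. We write $n$ for the dimension of $X$ and $a(X)$ for its algebraic dimension, the transcendence degree of its field of meromorphic functions. One calls $X$ {\em Moishezon} if $a(X)=n$. For $x\in X$, the ideal sheaf of $x$ is $\Ic_x$, and $\cx_x=\Oc_X/\Ic_x$.

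\subsection{The comparison functor}
There is an obvious exact functor
\[
\rho_X:D^b(\Coh X)\longrightarrow \Dcoh(X).
\]
Morphisms between shifts of sheaves are the Yoneda groups $\Ext^i_{\Coh X}$ on the left and the usual groups $\Ext^i_{\Oc_X}$ on the right. The algebraic counterpart of $\rho_X$ is an equivalence for noetherian schemes \cite[Expos\'e II]{SGA6}. Bondal and Van den Bergh \cite[\S5]{BV} raised the analytic question and proved that $\rho_X$ is an equivalence when $X$ is a surface.

Voisin \cite{Vo} showed that on a generic torus of dimension at least three, $\Ic_x$ has no finite locally free resolution. This does not decide the question, because $\Ic_x$ is itself a coherent sheaf. To our knowledge the question has remained open in every dimension greater than two.

Call a complex torus of dimension $n$ {\em generic} if it has no nonzero rational Hodge class in degree $2p$ for $0<p<n$. Such tori exist in every dimension greater than one; see \S\ref{tori}.

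\begin{thm}\label{main1}
Let $X$ be a generic torus of dimension $n\ge3$ and let $x\in X$.
\begin{enumerate}
\item The derived dual of $\Ic_x$ is not isomorphic, in the derived category of $\Oc_X$-modules, to any complex of coherent sheaves, bounded or not.
\item The functor $\rho_X$ is not full, not faithful and not essentially surjective.
\item There is no exact equivalence of any kind between $D^b(\Coh X)$ and $\Dcoh(X)$.
\end{enumerate}
\end{thm}

The phenomenon is not confined to tori. In each dimension $n\ge3$ we give K\"ahler counterexamples that are simply connected, and K\"ahler counterexamples of any algebraic dimension $a\le n-3$.

\subsection{Generators}
A set of objects {\em generates} a triangulated category if it is contained in no proper thick subcategory. A {\em classical generator} is a single object which generates. It is a {\em strong generator} if every object can be built from it by finite sums, shifts, direct summands and a number of cones that is bounded independently of the object.

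Bondal and Van den Bergh \cite{BV} proved that smooth varieties have strong generators. They also proved that a compact surface without curves has none, because its derived category carries a non-representable cohomological functor of finite type. To\"en and Vaqui\'e \cite{TV} then proved that $X$ is Moishezon if and only if the natural dg-enhancement of $\Dcoh(X)$ has a generator whose endomorphism dga is homologically smooth and proper. They view $X$ as a family of point objects inside a moduli stack, and smoothness is what makes that stack algebraic. Their result leaves open whether a generator alone forces $X$ to be algebraic. It does.

\begin{thm}\label{main2}
For a compact complex manifold $X$ the following are equivalent.
\begin{enumerate}
\item $X$ is Moishezon.
\item $\Dcoh(X)$ has a strong generator.
\item $\Dcoh(X)$ has a classical generator.
\item $\Dcoh(X)$ is generated by countably many objects.
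\end{enumerate}
\end{thm}

We keep the idea of \cite{TV} that points should be separated by algebraic data attached to the generator, but we use neither their theorem nor moduli stacks. Conditions (2)--(4) refer only to the triangulated category, and (3) passes to the target of any essentially surjective exact functor. This gives the following consequence, in which the functors need not be $\cx$-linear or come from a kernel.

\begin{cor}
Suppose that $Y$ is Moishezon and that $\Dcoh(X)$ is equivalent to $\Dcoh(Y)$, to a semiorthogonal component of it, or to a Verdier quotient of it. Then $X$ is Moishezon.
\end{cor}

\begin{rem}
We do not decide whether $\rho_X$ is always an equivalence when $a(X)\ge n-2$. Nor do we decide whether representability of all cohomological functors of finite type implies that $X$ is Moishezon.
\end{rem}

\section{The dg-category $\Pc_\As$}

\subsection{Cohesive modules}
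Let $\As=(\A^{0,\bullet}(X),\dbar)$ be the Dolbeault dga.

\begin{defn}[\cite{Bl}]
A {\em cohesive module} $E=(E^\bullet,\Eb)$ is a $\mathbb Z$-graded $C^\infty$ complex vector bundle of finite total rank, together with an operator $\Eb$ of total degree one on $\A^{0,\bullet}(X,E^\bullet)$ which obeys the Leibniz rule for $\dbar$ and satisfies $\Eb^2=0$. These are the objects of a dg-category $\Pc_\As$ with
\[
\Pc_\As(E,F)=\A^{0,\bullet}(X,\Hom(E^\bullet,F^\bullet)),\qquad
d\phi=\mathbb F\phi-(-1)^{|\phi|}\phi\,\Eb .
\]
\end{defn}

Let $\Eb^k$ be the part of $\Eb$ that raises form degree by $k$. Then $\Eb^0$ is a bundle map of square zero. The following theorem is due to Block \cite[\S\S2, 4, 5]{Bl}. A detailed treatment of the equivalence and of the local normal form is in \cite{BSW}.

\begin{thm}\label{block}
\begin{enumerate}
\item $\Pc_\As$ is pretriangulated. The cone of a closed morphism $\phi:E\to F$ of degree zero is $F^\bullet\oplus E[1]^\bullet$ with the connection
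$\left(\begin{smallmatrix}\mathbb F&\phi\\0&\Eb[1]\end{smallmatrix}\right)$.
\item Sending $E$ to the complex of sheaves $(\A_X^{0,\bullet}(E^\bullet),\Eb)$ is an exact equivalence $\Ho\Pc_\As\to\Dcoh(X)$.
\item Every point has a polydisc neighborhood on which $\Eb$ is conjugate, by an automorphism of total degree zero that is linear over $(0,\bullet)$-forms, to the connection $\delta+\dbar$ of a complex of trivial holomorphic bundles with differential $\delta$.
\item The complexes $\Pc_\As(E,F)$ have finite dimensional cohomology, and
\[
\Hom_{\Dcoh(X)}(E,F)^*\cong\Hom_{\Dcoh(X)}(F,E\otimes K_X[n]).
\]
\end{enumerate}
\end{thm}

We use (2) to identify cohesive modules with objects of $\Dcoh(X)$.

\subsection{Supports and duals}\label{supports}
The support $\Supp E$ is the union of the supports of the cohomology sheaves of $E$. It is an analytic subset of $X$. By Theorem \ref{block}(3) and Nakayama's lemma,
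\begin{equation}\label{supp}
x\in\Supp E\quad\Longleftrightarrow\quad (E^\bullet_x,\Eb^0_x)\ \text{ is not acyclic},
\end{equation}
where $E_x^\bullet$ is the fiber at $x$.

The dual bundle with the transposed connection is a cohesive module $E^\vee$, and $E^{\vee\vee}\cong E$. The pairing of $E^\vee$ with $E$ identifies $E^\vee$ with the derived dual $R\mathcal Hom(E,\Oc_X)$, as one checks locally using Theorem \ref{block}(3).

The Chern character of $E$ is the rational class $\sum(-1)^i\operatorname{ch}(E^i)$. It is represented by a sum of closed forms of type $(p,p)$, by \cite{Q} and \cite{BSW}. In particular the Chern classes of a coherent sheaf on a K\"ahler manifold are Hodge classes.

\subsection{Triangular connections}\label{triangular}
Let $(G_1,\dots,G_N)$ be a finite sequence of cohesive modules, and let $G=(G^\bullet,\Gb)$ be their direct sum. Put
\[
\nf=\bigoplus_{i<j}\Pc_\As(G_j,G_i)\subset\Pc_\As(G,G),
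\]
and give the summand indexed by $i<j$ the {\em weight} $j-i$. We write weights as subscripts and degrees as superscripts. The differential preserves weight and composition adds weights, so $\nf$ is a nilpotent dga without unit.

If $q\in\nf^1$ satisfies the Maurer--Cartan equation $dq+q^2=0$, then
\[
G_q=(G^\bullet,\Gb+q)
\]
is a cohesive module. These are the one-sided twisted complexes of Bondal and Kapranov \cite{BK}. For $u\in\nf^0_m$, the gauge transformation $1+u$ is an isomorphism from $G_q$ to $G_{q'}$, where $\Gb+q'=(1+u)(\Gb+q)(1+u)^{-1}$. Thus
\begin{equation}\label{gauge}
q'\equiv q-du\quad\text{modulo terms of weight greater than }m.
\end{equation}

\begin{lem}\label{thick}
Let $E$ lie in the thick subcategory generated by a set $\Gc$ of cohesive modules. Then $E\oplus E[1]\cong G_q$ in $\Ho\Pc_\As$, for some finite sequence of shifts of members of $\Gc$ and some Maurer--Cartan element $q$.
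\end{lem}
\begin{proof}
By Theorem \ref{block}(1), the modules $G_q$ arising from such sequences are closed under shifts and cones. Up to isomorphism they therefore form the triangulated subcategory generated by $\Gc$. The thick subcategory consists of their direct summands, so some $G_q$ is isomorphic to $E\oplus E'$. The cone of its endomorphism $0\oplus 1_{E'}$ is $E\oplus E[1]$.
\end{proof}

The next lemma is Kuranishi's gauge fixing. Nilpotence removes any question of convergence.

\begin{lem}\label{finite}
There is a finite dimensional subspace $W\subset\nf^1$ such that every Maurer--Cartan element is gauge equivalent to one in $W$.
\end{lem}
\begin{proof}
Choose a decomposition $\nf=H\oplus B\oplus C$, compatible with weight and degree, such that $B$ is the space of coboundaries and $H\oplus B$ is the space of cocycles. The space $H$ is finite dimensional by Theorem \ref{block}(4). Let $\pi$ be the projection onto $H$. Let $h$ vanish on $H\oplus C$ and be the inverse of $d:C\to B$ on $B$. Then $1=\pi+dh+hd$.

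By \eqref{gauge}, the gauge transformation $1+hq_m$ removes the $B$-component of $q_m$ and leaves the lower weights unchanged. Applying this for $m=1,\dots,N-1$ in turn, we may assume that $hq=0$. Then
\[
q=\pi q+hdq=\pi q-h(q^2).
\]
Define finite dimensional spaces inductively by
\[
W_m=H^1_m+\sum_{a+b=m}h(W_aW_b)\qquad(a,b\ge1),
\]
where $W_aW_b$ is the span of the products. Induction on $m$ shows that $q_m\in W_m$. Take $W=\bigoplus W_m$.
\end{proof}

\section{Complexes of coherent sheaves}

In this section we isolate a property of a point which prevents $\rho_X$ from being an equivalence. Points with this property are produced in \S\ref{examples}.

\subsection{Solitary points}
\begin{defn}
Let $Z$ be a compact complex manifold of dimension at least three. A point $x\in Z$ is {\em solitary} if
\begin{enumerate}
\item $x$ is an isolated point of every proper analytic subset of $Z$ that contains it, and
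\item every reflexive coherent sheaf on $Z$ is locally free at $x$.
\end{enumerate}
\end{defn}

\begin{thm}\label{solitary}
Let $Z\subset X$ be a closed submanifold, possibly $X$ itself, and let $x$ be a solitary point of $Z$. Then
\[
\Ext^i_{\Coh X}(\cx_x,\Oc_Z)=0\qquad\text{for all } i,
\]
and $\rho_X$ is neither full nor essentially surjective. If $Z=X$ and $E$ is a cohesive module representing $\Ic_x$, then $E^\vee$ is not isomorphic to any complex of coherent sheaves.
\end{thm}

We prove this through three lemmas. We will need the following removable singularity theorem \cite{Sch}: if $V$ is a locally free sheaf on a manifold of dimension at least three and $j$ is the inclusion of the complement of a finite set, then
\begin{equation}\label{scheja}
j_*j^*V=V,\qquad R^1j_*j^*V=0 .
\end{equation}
The second equality fails on surfaces.

\subsection{An exact hull}
Let $j:X\setminus\{x\}\to X$ be the inclusion, and let $\Coh_ZX$ be the category of coherent sheaves on $X$ whose support lies in $Z$.

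\begin{lem}\label{hull}
The formula $\Lambda\Fc=j_*j^*\Fc$ defines an exact functor from $\Coh_ZX$ to itself. The natural map $\Fc\to\Lambda\Fc$ is an isomorphism for $\Fc=\Oc_Z$, and $\Lambda\cx_x=0$.
\end{lem}
\begin{proof}
The last sentence is clear. For the first, it suffices to show that $j_*j^*\Fc$ is coherent and $R^1j_*j^*\Fc=0$ for every $\Fc$ in $\Coh_ZX$. Both assertions are trivial away from $x$.

Suppose first that $\Fc$ is an $\Oc_Z$-module. The set where it is not locally free over $\Oc_Z$ is a proper analytic subset of $Z$. By condition (1), $\Fc$ is locally free on a punctured neighborhood of $x$ in $Z$, and there it agrees with its double dual $\Fc^{**}$ over $\Oc_Z$. By condition (2), $\Fc^{**}$ is free near $x$. Hence \eqref{scheja} gives $j_*j^*\Fc=\Fc^{**}$ near $x$, and $R^1j_*j^*\Fc=0$.

A general $\Fc$ is annihilated by a power of the ideal $\Ic_Z$, so it has a finite filtration whose quotients are $\Oc_Z$-modules. The long exact sequence of $R^\bullet j_*$ shows that the two assertions together are preserved by extensions.
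\end{proof}

\begin{lem}\label{vanish}
$\Ext^i_{\Coh X}(\cx_x,\Oc_Z)=0$ for all $i$.
\end{lem}
\begin{proof}
This is clear for $i\le0$. For $i\geq1$, represent a class by an exact sequence of coherent sheaves
\begin{equation}\label{yoneda}
0\to\Oc_Z\to\Fc_i\to\Fc_{i-1}\to\cdots\to\Fc_1\to\cx_x\to0 .
\end{equation}
A standard argument lets us assume that every term is supported in $Z$. Suppose that $k\ge2$ and that the terms to the left of $\Fc_k$ are supported in $Z$. So is the kernel $\mathcal K$ of $\Fc_k\to\Fc_{k-1}$. By the Artin--Rees lemma and compactness, $\mathcal N=\Ic_Z^m\Fc_k$ meets $\mathcal K$ in zero for large $m$. Hence $\mathcal N$ injects into $\Fc_{k-1}$. Dividing both $\Fc_k$ and $\Fc_{k-1}$ by $\mathcal N$ gives an equivalent extension whose $k$th term is supported in $Z$. Do this for $k=i,\dots,2$. Exactness then forces $\Fc_1$ to be supported in $Z$ as well.

By Lemma \ref{hull}, the sequence \eqref{yoneda} now maps to the exact sequence of coherent sheaves
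\[
0\to\Oc_Z\to\Lambda\Fc_i\to\Lambda\Fc_{i-1}\to\cdots\to\Lambda\Fc_1\to0\to0,
\]
and the map is the identity on $\Oc_Z$. So the class of \eqref{yoneda} is the pullback of an element of $\Ext^i_{\Coh X}(0,\Oc_Z)=0$.
\end{proof}

\begin{lem}\label{split}
Suppose that $C\in\Dcoh(X)$ has exactly two cohomology sheaves, $\Oc_Z$ in degree $p$ and $\cx_x$ in degree $p'>p$. If $C$ is isomorphic to a complex of coherent sheaves, then $C\cong\Oc_Z[-p]\oplus\cx_x[-p']$.
\end{lem}
\begin{proof}
Canonical truncations of a complex of coherent sheaves are again such complexes. So we may take the complex to be bounded and form its truncation triangle in $D^b(\Coh X)$. The connecting morphism lies in $\Ext^{p'-p+1}_{\Coh X}(\cx_x,\Oc_Z)$, which vanishes by Lemma \ref{vanish}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{solitary}]
The vanishing is Lemma \ref{vanish}. On the other hand, Theorem \ref{block}(4) gives
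\[
\Ext^n_{\Oc_X}(\cx_x,\Oc_Z)\cong\Hom(\Oc_Z,\cx_x\otimes K_X)^*\cong\cx .
\]
Therefore $\rho_X$ is not full. Take a nonzero element $\phi$ of this group and complete it to a triangle
\[
\Oc_Z[n-1]\longrightarrow C\longrightarrow\cx_x\stackrel{\phi}{\longrightarrow}\Oc_Z[n].
\]
If $C$ were isomorphic to a complex of coherent sheaves, Lemma \ref{split} would give a morphism $\cx_x\to C$ inducing an isomorphism on cohomology in degree zero. Then $C\to\cx_x$ would have a section, and $\phi$ would vanish. So $\rho_X$ is not essentially surjective.

Now let $Z=X$. The Koszul resolution shows that the cohomology sheaves of $E^\vee$ are $\Oc_X$ in degree $0$ and $\cx_x$ in degree $n-1$. If $E^\vee$ were isomorphic to a complex of coherent sheaves, $\Oc_X$ would be a direct summand of it by Lemma \ref{split}. Dualizing again, $\Oc_X$ would be a direct summand of $\Ic_x$. This is impossible, since $\Ic_x$ has no nonzero global section.
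\end{proof}

\begin{rem}
Voisin's theorem shows that the components $\Eb^k$ with $k\ge2$ cannot be dispensed with in Theorem \ref{block}(2). Theorem \ref{solitary} shows that they cannot be traded for singularities either. Allowing arbitrary coherent sheaves in place of holomorphic bundles still does not produce all cohesive modules.
\end{rem}

\section{Generators}

\subsection{Supports at a very general point}
Theorem \ref{main2} follows from a more precise statement, which bounds from below the supports of all objects that can be built from countably many given ones.

\begin{thm}\label{supportthm}
Let $\Gc$ be a countable set of objects of $\Dcoh(X)$. There is a meagre subset $\Sigma\subset X$ such that
\[
\dim_x\Supp E\ \ge\ n-a(X)
\]
for every $E$ in the thick subcategory generated by $\Gc$ and every point $x\in\Supp E\setminus\Sigma$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main2}]
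The implications $(2)\Rightarrow(3)\Rightarrow(4)$ are trivial. Assume (4) and apply Theorem \ref{supportthm} to a countable generating set. By Baire's theorem there is a point $x\notin\Sigma$. Taking $E=\cx_x$ gives $0\ge n-a(X)$, which is (1).

The implication $(1)\Rightarrow(2)$ is known, and we recall the argument. By \cite{Mo} there is a modification $\pi:X'\to X$ with $X'$ a projective manifold. By GAGA and \cite{BV}, $\Dcoh(X')$ has a strong generator. Since $R\pi_*\Oc_{X'}=\Oc_X$, the projection formula gives $E\cong R\pi_*L\pi^*E$ for all $E$. So $R\pi_*$ is essentially surjective, and it takes a strong generator to a strong generator.
\end{proof}

It remains to prove Theorem \ref{supportthm}. We first study one family of triangular connections.

\subsection{The universal connection}
Fix a sequence $(G_1,\dots,G_N)$, and keep the notation $G$, $\Gb$, $\nf$, $W$ of \S\ref{triangular}. The set
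\[
T=\{q\in W\mid dq+q^2=0\}
\]
is an algebraic subset of $W$. Let $R$ be its reduced coordinate ring, and let $R_e\subset R$ be the image of the polynomials on $W$ of degree at most $e$. The inclusion $T\subset W$ is an element $\qb\in W\otimes R_1$. It satisfies the Maurer--Cartan equation in $\nf\otimes R$. Here and below tensor products are algebraic and taken over $\cx$.

For $x\in X$, take the part of form degree zero of the connection $\Gb+\qb$ at $x$:
\[
\delta(x)=\Gb^0_x+\qb^{(0)}_x\ \in\ \End(G^\bullet_x)\otimes R_1 .
\]
Let $r$ be the total rank of $G^\bullet$ and put $\ell=\lceil r/2\rceil$. Define $J_x\subset R$ to be the ideal generated by the $\ell\times\ell$ minors of $\delta(x)$. By the Cauchy--Binet formula, it does not change if $\delta(x)$ is conjugated by an invertible matrix over $R$. Finally put $V=R_\ell$. This is a finite dimensional space which does not depend on $x$.

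\begin{lem}\label{minors}
For $q\in T$, the point $x$ lies in $\Supp G_q$ if and only if every element of $J_x\cap V$ vanishes at $q$.
\end{lem}
\begin{proof}
An operator of square zero on a space of dimension $r$ has rank at most $r/2$, with equality exactly when it is acyclic. By \eqref{supp}, $x\in\Supp G_q$ if and only if the value of $\delta(x)$ at $q$ has rank less than $\ell$. This says that $J_x$ vanishes at $q$. The minors which generate $J_x$ lie in $V$, because the entries of $\delta(x)$ lie in $R_1$.
\end{proof}

The matrix $\delta(x)$ is only smooth in $x$. We next make it locally holomorphic in $x$ while keeping it polynomial in $q$. Cover $X$ by finitely many polydiscs $U$ on which Theorem \ref{block}(3) applies to all of $G_1,\dots,G_N$. The argument is the usual one for the invariance of Maurer--Cartan classes under quasi-isomorphism, as in \cite{GM}.

\begin{lem}\label{holomorphic}
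For each $U$ there is an $r\times r$ matrix $\delta_U$ with entries in $\Oc(U)\otimes R$ such that, for all $x\in U$, the matrix $\delta_U(x)$ is conjugate to $\delta(x)$ over $R$.
\end{lem}
\begin{proof}
After a block diagonal gauge transformation over $U$, each $G_i$ is a complex of trivial holomorphic bundles. Let $\nf_U$ be the analogue of $\nf$ over $U$. Let $\mf_U\subset\nf_U$ be the sub-dga of holomorphic sections of form degree zero. By Dolbeault's lemma for a polydisc, the inclusion is a quasi-isomorphism in each weight. So $(\nf_U/\mf_U)\otimes R$ is acyclic in each weight.

We claim that $\qb|_U$ is gauge equivalent, within $\nf_U\otimes R$, to an element of $\mf_U\otimes R$. Suppose that its components of weight less than $m$ already lie in $\mf_U\otimes R$. Then
\[
d\qb_m=-\sum_{a+b=m}\qb_a\qb_b\ \in\ \mf_U\otimes R .
\]
By acyclicity there is an element $u\in\nf_U\otimes R$ of weight $m$ and degree zero with $\qb_m-du\in\mf_U\otimes R$. By \eqref{gauge}, after applying $1+u$ all components of weight at most $m$ lie in $\mf_U\otimes R$. The claim follows after $N-1$ steps.

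The transformed connection has the form $\delta_U+\dbar$, where $\delta_U$ has entries in $\Oc(U)\otimes R$. At each $x\in U$, the part of form degree zero of the composite gauge transformation is an invertible matrix over $R$. It conjugates $\delta(x)$ to $\delta_U(x)$.
\end{proof}

\subsection{Meromorphic functions}
The subspace $J_x\cap V$ of $V$ was defined globally on $X$, and Lemma \ref{holomorphic} computes it locally from holomorphic data. Together these facts produce meromorphic functions.

\begin{lem}\label{meromorphic}
There are meromorphic functions $f_1,\dots,f_t$ on $X$ and, for each $U$, a countable union $\Sigma_U$ of proper analytic subsets of $U$, with the following property. The functions $f_i$ are holomorphic at each point of $U\setminus\Sigma_U$, and for $x,x'\in U\setminus\Sigma_U$,
\[
f_i(x)=f_i(x')\ \text{ for all } i\quad\Longrightarrow\quad J_x\cap V=J_{x'}\cap V .
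\]
\end{lem}
\begin{proof}
Fix $U$, and let $K$ be its field of meromorphic functions. Let $\mu_1,\dots,\mu_s\in\Oc(U)\otimes R$ be the $\ell\times\ell$ minors of $\delta_U$. Their values at $x$ generate $J_x$, by Lemma \ref{holomorphic}. For $e\ge0$ the formula
\[
M_e(x)(g_1,\dots,g_s)=\sum_i g_i\,\mu_i(x)
\]
defines a holomorphic family of linear maps $R_e^{\,s}\to V_e$, for a suitable finite dimensional space $V_e$ with $V\subset V_e\subset R$. Let $L_e(x)$ be the intersection of $V$ with the image of $M_e(x)$. Then $J_x\cap V$ is the increasing union of the spaces $L_e(x)$. If $\overline M_e$ denotes $M_e$ followed by the projection to $V_e/V$, then
\begin{equation}\label{dim}
\dim L_e(x)=\rk M_e(x)-\rk\overline M_e(x).
\end{equation}

Regard $M_e$ as a matrix over $K$ and define $L_e\subset K\otimes V$ in the same way. The analogue of \eqref{dim} holds over $K$. The spaces $L_e$ increase with $e$, so they are equal to a fixed space $L$ for all $e\ge e_0$. Choose a basis $v_1,\dots,v_k$ of $L$ over $K$. For each $e\ge e_0$, write $v_i=M_ew_{i,e}$ with $w_{i,e}\in K\otimes R_e^{\,s}$. Outside a proper analytic subset $\Sigma_e\subset U$, the following hold:
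\begin{itemize}
\item the $w_{i,e}$ and the $v_i$ are holomorphic;
\item the vectors $v_i(x)$ are linearly independent;
\item $M_e(x)$ and $\overline M_e(x)$ have their generic ranks.
\end{itemize}
At such a point the $v_i(x)$ lie in $L_e(x)$, and by \eqref{dim} they form a basis of it. Hence they form a basis of $J_x\cap V$ for every $x\in U$ outside $\bigcup_{e\ge e_0}\Sigma_e$.

Fix a basis of $V$, and let $p^U_I\in K$ be the Pl\"ucker coordinates of $v_1\wedge\cdots\wedge v_k$. Suppose that two polydiscs $U$ and $U'$ meet. On a dense subset of $U\cap U'$ both constructions describe the same subspace $J_x\cap V$. So the integer $k$ is the same for both, and
\[
p^U_I\,p^{U'}_{I'}=p^U_{I'}\,p^{U'}_I\qquad\text{on }U\cap U'
\]
for all indices $I$ and $I'$. Since $X$ is connected, there is an index $I_0$ such that no $p^U_{I_0}$ vanishes identically. The ratios $p_I^U/p^U_{I_0}$ then glue to meromorphic functions on $X$, and these are the $f_i$. Let $\Sigma_U$ be the union of the $\Sigma_e$ and the zero set of $p^U_{I_0}$. A subspace is determined by the ratios of its Pl\"ucker coordinates, so the lemma follows.
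\end{proof}

\begin{proof}[Proof of Theorem \ref{supportthm}]
Represent the members of $\Gc$ by cohesive modules. There are only countably many finite sequences of shifts of these. Let $\Sigma$ be the union, over all such sequences, of the sets $\Sigma_U$ given by Lemma \ref{meromorphic}. It is meagre.

Let $E$ be in the thick subcategory generated by $\Gc$, and let $x\in\Supp E\setminus\Sigma$. By Lemmas \ref{thick} and \ref{finite}, we have $\Supp E=\Supp G_q$ for one of our sequences and some $q\in T$. Choose a polydisc $U$ of the corresponding cover which contains $x$. The map $f=(f_1,\dots,f_t)$ is holomorphic on a connected neighborhood $U_0\subset U$ of $x$.

Meromorphic functions whose differentials are linearly independent at some point are algebraically independent. So the rank of $df$ is at most $a(X)$ everywhere on $U_0$. By upper semicontinuity of fiber dimension, the fiber of $f|_{U_0}$ through $x$ has an irreducible component $Y$ with
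\[
x\in Y,\qquad\dim Y\ge n-a(X).
\]
None of the analytic sets which make up $\Sigma_U$ contains $x$. Each of them therefore meets $Y$ in a nowhere dense set, and $Y\setminus\Sigma_U$ is dense in $Y$ by Baire's theorem.

For $x'\in Y\setminus\Sigma_U$, Lemma \ref{meromorphic} gives $J_{x'}\cap V=J_x\cap V$. Since $x\in\Supp G_q$, Lemma \ref{minors} shows that $x'\in\Supp G_q$. Supports are closed, so $Y\subset\Supp E$.
\end{proof}

\section{Examples}\label{examples}

\subsection{Generic tori}\label{tori}
Let $n\ge2$, and consider the complex structures on $\mathbb R^{2n}/\mathbb Z^{2n}$ that induce a given orientation. Fix a nonzero rational class of degree $2p$, with $0<p<n$. The complex structures for which it has type $(p,p)$ form an analytic subset of the period domain. This subset is proper. Otherwise the class would be fixed by the circle groups of all these complex structures. They generate $SL_{2n}(\mathbb R)$, which fixes no nonzero vector in the $2p$th exterior power. It follows that a very general torus is generic in our sense.

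The next proposition is not new; see \cite{Vo} and \cite{Ve}. We include its short derivation from the theorem of Bando and Siu \cite{BS}. The form of that theorem we use is this: on a compact K\"ahler manifold $(X,\omega)$, a stable reflexive sheaf with $c_1=0$ and $c_2\cdot[\omega]^{n-2}=0$ is locally free.

\begin{prop}\label{reflexive}
Let $X$ be a generic torus of dimension $n\ge3$. Then every proper analytic subset of $X$ is finite, and every reflexive sheaf on $X$ is locally free. In particular every point of $X$ is solitary.
\end{prop}
\begin{proof}
An irreducible subvariety of a compact K\"ahler manifold defines a nonzero Hodge class. This gives the first assertion.

By \S\ref{supports}, every coherent sheaf on $X$ has $c_1=c_2=0$ in rational cohomology. So stable reflexive sheaves are locally free. This includes those of rank one. We proceed by induction on the rank. If a reflexive sheaf $\Fc$ is not stable, there is an exact sequence
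\[
0\to\Fc'\to\Fc\to\Fc''\to0
\]
with $\Fc''$ torsion free and with $\Fc'$ and $\Fc''$ of positive rank. The sheaf $\Fc'$ is then reflexive. By induction, $\Fc'$ and $(\Fc'')^{**}$ are locally free.

Let $j$ be the inclusion of the complement of a finite set outside which all three sheaves are locally free. We have $j_*j^*\Fc=\Fc$ because $\Fc$ is reflexive, and $j_*j^*\Fc''=(\Fc'')^{**}$. By \eqref{scheja}, applying $j_*j^*$ gives an exact sequence
\[
0\to\Fc'\to\Fc\to(\Fc'')^{**}\to0 .
\]
Hence $\Fc$ is locally free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Proposition \ref{reflexive} and Theorem \ref{solitary} give (1). They also show that $\rho_X$ is neither full nor essentially surjective.

We show that $\rho_X$ is not faithful. Coherent sheaves are closed under extensions, so $\rho_X$ is bijective on $\Ext^1$. The group $H^n(X,\Oc_X)=\bigwedge^nH^1(X,\Oc_X)$ is nonzero and is spanned by products of classes of degree one. Hence $\Ext^n_{\Coh X}(\Oc_X,\Oc_X)\ne0$. By Lemma \ref{vanish} and the long exact sequence of $0\to\Ic_x\to\Oc_X\to\cx_x\to0$,
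\[
\Ext^n_{\Coh X}(\Ic_x,\Oc_X)\cong\Ext^n_{\Coh X}(\Oc_X,\Oc_X)\ne0 .
\]
But $K_X$ is trivial, so Theorem \ref{block}(4) gives
\[
\Ext^n_{\Oc_X}(\Ic_x,\Oc_X)\cong H^0(X,\Ic_x)^*=0 .
\]
This completes the proof of (2).

For (3), Theorem \ref{block}(4) shows that in $\Dcoh(X)$ the condition $\Hom(E,F)\ne0$ implies $\Hom(F,E[n])\ne0$. This property is preserved by exact equivalences. By Lemma \ref{vanish}, it fails in $D^b(\Coh X)$ for $E=\Oc_X$ and $F=\cx_x$.
\end{proof}

\begin{rem}
The same tori show that generation in Theorem \ref{main2} cannot be replaced by the weaker condition of having zero orthogonal. Suppose that $\Hom(\cx_x,E[i])=0$ for all $i$. Then $x\notin\Supp E$, so $\Supp E$ is finite. If also $\Hom(\Oc_X,E[i])=0$ for all $i$, then $E=0$. Thus $\Oc_X\oplus\cx_x$ has zero orthogonal, although $a(X)=0$.
\end{rem}

\subsection{Kummer manifolds}
Let $Z$ be a generic torus of dimension $n\ge3$, and let $b:\widetilde Z\to Z$ be the blow-up of its two-torsion points. Let $p:\widetilde Z\to X$ be the quotient by the involution induced by $-1$. Then $X$ is a compact K\"ahler manifold, and it is simply connected \cite{Sp}.

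\begin{prop}
The functor $\rho_X$ is neither full nor essentially surjective.
\end{prop}
\begin{proof}
Choose a point $y\in\widetilde Z$ off the exceptional divisor, and put $x=p(y)$. Both $p$ and $b$ are local biholomorphisms at $y$.

If $Y\subset X$ is a proper analytic subset, then $b(p^{-1}Y)$ is a proper analytic subset of $Z$, hence finite. So $x$ is isolated in $Y$ whenever it belongs to $Y$. If $\Fc$ is a reflexive sheaf on $X$, then $(b_*p^*\Fc)^{**}$ is locally free by Proposition \ref{reflexive}. Its germ at $b(y)$ is the germ of $\Fc$ at $x$. Thus $x$ is solitary, and Theorem \ref{solitary} applies.
\end{proof}

\subsection{Manifolds containing a torus}
Theorem \ref{solitary} places no condition on the embedding of $Z$, so it also gives the following.

\begin{prop}
If a compact complex manifold $X$ contains a generic torus of dimension at least three as a submanifold, then $\rho_X$ is neither full nor essentially surjective.
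\end{prop}

For $0\le a\le n-3$, take $X=Z\times\mathbb P^a$ with $Z$ a generic torus of dimension $n-a$. The torus $Z$ has no divisors, so meromorphic functions on $X$ are pulled back from $\mathbb P^a$. Hence $X$ is a K\"ahler counterexample of dimension $n$ and algebraic dimension $a$.

\end{document}
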